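\documentclass{amsart}
\usepackage{amssymb,amsmath,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{ques}{Question}

\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\diam}{diam}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\spl}[2]{\langle #1 \mid #2\rangle}

\begin{document}

\begin{abstract}
We show that the mapping class group of a finite type surface has a finite index subgroup in which every two-generator subgroup is quasi-isometrically embedded. Consequently the two-generator purely pseudo-Anosov subgroups of this finite index subgroup are convex cocompact, which answers a question of Farb and Mosher virtually in rank two. The proof carries Carr's essential hyperplanes from right-angled Artin groups over to subsurface projections. In general the theorem fails for the full mapping class group, and it fails for three generators in every finite index subgroup.
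\end{abstract}

\title[Distortion of two-generator subgroups]{Mapping class groups virtually have no distorted two-generator subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\begin{defn}
Let $S$ be a closed, connected, oriented surface with finitely many points removed. The \emph{mapping class group} $\Mod(S)$ is the group of isotopy classes of orientation-preserving homeomorphisms of $S$. A finitely generated subgroup is \emph{undistorted} if its inclusion is a quasi-isometric embedding for the word metrics.
\end{defn}

Distorted subgroups of $\Mod(S)$ are plentiful, and it is hard to decide whether a given subgroup is one of them, even when it is known to be free. Farb and Mosher asked whether a finitely generated free subgroup must be convex cocompact if it is \emph{purely pseudo-Anosov}, meaning that all its nontrivial elements are pseudo-Anosov \cite[Question 1.5]{FM02}. By Bestvina, Bromberg, Kent and Leininger \cite{BBKL20}, this amounts to asking whether such a subgroup is undistorted.

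For right-angled Artin groups, the case of two generators is completely understood. Baudisch found the isomorphism types \cite{Bau81}, and Carr found the geometry.

\begin{thm}[Carr \cite{Car14}]
In a right-angled Artin group, any two non-commuting elements generate an undistorted free group of rank two.
\end{thm}

The metric results in this direction for $\Mod(S)$ replace the generators by powers. High powers of suitably supported mapping classes generate undistorted right-angled Artin groups \cite{CLM12, Run21}, and uniform powers of two independent pseudo-Anosov classes generate a convex cocompact group \cite{Fuj15}. See \cite{OP26} for recent results of this kind in hierarchically hyperbolic groups. Without powers, Leininger and Margalit proved the analogue of Baudisch's theorem for pure braid groups \cite{LM10}. The question of Farb and Mosher has a positive answer inside certain subgroups of infinite index, such as surface groups and fibered $3$-manifold groups \cite{KLS09, DKL14, LR23} and suitably embedded right-angled Artin groups \cite{KMT17}.

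Our main theorem gives Carr's conclusion throughout a subgroup of finite index, with no powers and no assumption on the supports of the generators.

\begin{thm}\label{main}
There is a torsion-free, finite index, normal subgroup $\Gamma<\Mod(S)$ with the following property. If $F$ is free of rank two and $\phi:F\to\Gamma$ is a homomorphism with non-abelian image, then $\phi$ is a quasi-isometric embedding.
\end{thm}

Such a $\phi$ is in particular injective, but injectivity by itself says nothing about distortion, as we recall in Section \ref{counter}. The next two corollaries depend on the metric statement.

\begin{corollary}\label{undistorted}
Every two-generator subgroup of $\Gamma$ is undistorted in $\Mod(S)$.
\end{corollary}

\begin{corollary}\label{cc}
Every two-generator purely pseudo-Anosov subgroup of $\Gamma$ is convex cocompact. If $S$ is closed of genus at least two and $H<\Gamma$ is any two-generator subgroup, then the associated extension of $H$ by $\pi_1(S)$ is hyperbolic if and only if it contains no $\mathbb{Z}^2$.
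\end{corollary}

We do not answer the question of Farb and Mosher for more generators or outside $\Gamma$.

The plan of the proof is Carr's. He takes a type of hyperplane that crosses the axis of the commutator and minimizes over Nielsen moves. This produces an \emph{essential} hyperplane, one that meets the tree of the subgroup exactly once. He then moves to hyperplanes closer to the axis of a generator in order to detect its powers. We replace hyperplanes of one type by a family of pairwise overlapping subsurfaces, as in Bestvina--Bromberg--Fujiwara \cite{BBF15}, and we carry out the minimization in a hyperbolic space, in the spirit of \cite{Del91, KW03}. That step controls only the number of syllables in a word. Distortion can still hide in their exponents, since a generator may act elliptically. To control the exponents we arrange that $\Gamma$ satisfies a form of the ``no inter-osculation'' condition of Haglund and Wise \cite{HW08}. This lets us choose the family so that none of its members is disjoint from a certain part of the support of the generator.

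\section{Background}

If $S$ has genus $g$ and $n$ punctures with $3g-3+n\leq 1$, then $\Mod(S)$ is virtually free and there is nothing to prove. We assume that $3g-3+n\geq2$.

\subsection{Hyperbolic spaces}

We write $|x-y|$ for distance and $(x\cdot y)_w=\frac12(|x-w|+|y-w|-|x-y|)$. A metric space is \emph{$\delta$-hyperbolic} if
$$(x\cdot z)_w\geq\min\{(x\cdot y)_w,(y\cdot z)_w\}-\delta$$
for all $x,y,z,w$. Equivalently, among the three ways of pairing four points, the two largest sums of distances differ by at most $2\delta$. For an isometry $f$ we put $\ell(f)=\inf_x|x-fx|$ and $\tau(f)=\lim|x-f^nx|/n$, so that $\tau(f)\leq\ell(f)$.

\begin{lem}\label{chain}
The following hold in a $\delta$-hyperbolic space.
\begin{enumerate}
\item If $s=(x\cdot q)_p+(p\cdot y)_q$ and $s+\delta<|p-q|$, then
$$|x-y|\geq|x-p|+|p-q|+|q-y|-2s-2\delta.$$
\item Suppose $(x_{i-1}\cdot x_{i+1})_{x_i}\leq a$ and $|x_{i-1}-x_i|>2a+2\delta$ for all $i$. Then $(x_0\cdot x_{i+1})_{x_i}\leq a+\delta$ for $0<i<n$, and
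$$|x_0-x_n|\geq\sum_{i=1}^n\big(|x_{i-1}-x_i|-2a-2\delta\big).$$
\end{enumerate}
\end{lem}

\begin{proof}
In (1) we have $(x\cdot p)_q=|p-q|-(x\cdot q)_p>(p\cdot y)_q+\delta$. Hyperbolicity then gives $(x\cdot y)_q\leq(p\cdot y)_q+\delta$, and the inequality follows. The same step, applied inductively to $x_0,x_{i-1},x_i,x_{i+1}$, proves (2).
\end{proof}

\subsection{Domains and markings}

A \emph{domain} is an isotopy class of connected essential subsurface other than a pair of pants. We allow $S$ and annuli, and for an annulus $Y$ we let $\partial Y$ denote the core curve. Two distinct domains are \emph{orthogonal} if they can be made disjoint. If they cannot, then either one is properly nested in the other or they \emph{overlap}.

Each domain $Y$ has a curve graph $\C(Y)$ and a projection $\pi_Y$. The projection is defined on complete clean markings, and on multicurves that \emph{cut} $Y$. We write $d_Y(\mu,\nu)=\diam(\pi_Y(\mu)\cup\pi_Y(\nu))$. This satisfies the triangle inequality, and a subscript $Y$ will indicate a quantity computed with $d_Y$. The marking graph is locally finite, and $\Mod(S)$ acts on it properly and cocompactly. There is a constant $A=A(S)>0$ for which the following hold.

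\begin{enumerate}[label=(M\arabic*)]
\item Each $d_Y$ satisfies the hyperbolicity inequality with constant $A$. We have $d_Y(\mu,\nu)\leq A$ if the markings $\mu,\nu$ are equal or adjacent, or share a base curve that cuts $Y$. For every vertex $x\in\C(Y)$ there is a marking $\mu$ whose base contains $\partial Y$ with $\diam(\pi_Y(\mu)\cup\{x\})\leq A$ \cite{MM99, MM00}.
\item For markings $\mu,\nu$, only finitely many $Y$ have $d_Y(\mu,\nu)>A$. For each $t\geq A$, the distance from $\mu$ to $\nu$ is bounded above and below by linear functions of the sum of those $d_Y(\mu,\nu)$ that exceed $t$. The same holds for the mapping class group of a non-annular domain, with the sum taken over the domains it contains \cite[Theorem 6.12]{MM00}.
\item If $W$ and $Z$ overlap, and $\mu$ is a marking or a multicurve cutting both, then $d_W(\mu,\partial Z)\leq A$ or $d_Z(\mu,\partial W)\leq A$ \cite{Beh06}.
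\item If $Z$ is properly nested in $W$ and $d_Z(\mu,\nu)>A$, then
$$d_W(\mu,\partial Z)+d_W(\partial Z,\nu)\leq d_W(\mu,\nu)+A.$$
This is the bounded geodesic image theorem \cite[Theorem 3.1]{MM00}.
\item Any markings $\mu,\nu$ are joined by a path $(\mu_t)$ in the marking graph with $d_Y(\mu,\mu_t)\leq d_Y(\mu,\nu)+A$ for all $Y$ and $t$. A hierarchy path will do \cite{MM00}, \cite[Theorem 4.4]{BHS19}.
\item Given a curve $\alpha$ and a marking $\nu$, there is a marking $\nu'$ with $\alpha$ in its base such that $d_Y(\nu,\nu')\leq A$ for every $Y$ not cut by $\alpha$ \cite[\S3]{BKMM12}. We call $\nu'$ a \emph{gate} of $\nu$ at $\alpha$.
\end{enumerate}

\subsection{Pure mapping classes}

A mapping class is \emph{pure} if it preserves each curve of its canonical reduction system and each complementary component, and restricts to each component as the identity or a pseudo-Anosov. Nontrivial pure classes have infinite order. Some finite index subgroup consists of pure classes \cite{Iva92}, and $\Mod(S)$ is residually finite \cite{Gro74}.

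The \emph{support domains} of a pure class $f$ are its pseudo-Anosov components, together with the annuli about those reducing curves that bound no pseudo-Anosov component. The class $f$ is supported on their union. There is $\epsilon=\epsilon(S)>0$ such that $f$ has stable translation length at least $\epsilon$ on the curve graph of each support domain $Z$ \cite{MM99}. In particular $d_Z(\mu,f^k\mu)\geq\epsilon|k|$.

After enlarging $A$ we also have the usual displacement estimates. Suppose that $f$ preserves a domain $Y$ and has stable translation length $\tau$ on $\C(Y)$.

\begin{enumerate}[label=(M\arabic*),start=7]
\item If $\tau>0$, then for each $\mu$ there is $h\geq0$, the distance to a quasi-axis, such that $d_Y(\mu,f^k\mu)\leq 2h+|k|\tau+A$ for all $k$, and $d_Y(\mu,f^k\mu)\geq 2h+|k|\tau-A$ when $|k|\tau\geq A$. If $Y$ is an annulus and $\tau\geq0$, then $d_Y(\mu,f^k\mu)$ is within $A$ of $|k|\tau$ for all $k$.
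\end{enumerate}

\subsection{Overlapping families}

An \emph{overlapping family} is a nonempty set $\Y$ of pairwise overlapping domains. Such a family satisfies the projection axioms with uniform constants \cite[\S5]{BBF15}. Its projections can therefore be adjusted so that (M3) becomes an equality.

\begin{thm}[{\cite[Theorem 4.1]{BBFS19}}]\label{strong}
There is $\theta=\theta(S)$ with the following property. For any overlapping family $\Y$ there are nonempty sets $\pi'_W(V)\subset\C(W)$, for $V\neq W$ in $\Y$, which are equivariant under the stabilizer of $\Y$ and satisfy $\diam(\pi'_W(V)\cup\pi_W(\partial V))\leq\theta$. If $U,V,W$ are distinct and $\diam(\pi'_W(U)\cup\pi'_W(V))>\theta$, then $\pi'_V(U)=\pi'_V(W)$.
\end{thm}

\section{Splits}

\subsection{Interaction with domains}

A hyperplane divides a set of points in two. We use the following coarse substitute.

\begin{defn}
The \emph{split} between two pairs of points is
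$$\spl{a,b}{c,d}=\tfrac12\big(\min\{|a-c|+|b-d|,\ |a-d|+|b-c|\}-|a-b|-|c-d|\big).$$
\end{defn}

In a tree, a positive split is the distance between $[a,b]$ and $[c,d]$. In general the split is at most the distance from either of $a,b$ to either of $c,d$, and moving one point by $r$ changes it by at most $r$. For any point $w$,
\begin{equation}\label{gromov}
\spl{a,b}{c,d}=(a\cdot b)_w+(c\cdot d)_w-\max\{(a\cdot c)_w+(b\cdot d)_w,\ (a\cdot d)_w+(b\cdot c)_w\}.
\end{equation}

\begin{lem}[Crossing Lemma]\label{crossing}
Let $a,b,c,d$ be markings. If $\spl{a,b}{c,d}_W>2A$ and $\spl{a,c}{b,d}_Z>2A$, then $W$ and $Z$ are orthogonal.
\end{lem}

\begin{proof}
The two splits cannot both be positive in the same domain, so $W\neq Z$. Suppose the domains are not orthogonal. By symmetry we may assume that $Z$ overlaps $W$ or is properly nested in it. We have $d_Z(a,b)>2A$, so (M3) or (M4) gives
$$d_W(a,\partial Z)+d_W(\partial Z,b)\leq d_W(a,b)+2A.$$
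The same holds for $c,d$. Adding the two inequalities and using the triangle inequality gives $d_W(a,c)+d_W(b,d)\leq d_W(a,b)+d_W(c,d)+4A$, a contradiction.
\end{proof}

Carr uses the fact that an element of a right-angled Artin group preserves a hyperplane as soon as one of its powers does. The next lemma plays that role. Fix an integer $D$ with $(D-1)\epsilon>4A$.

\begin{lem}[Root Lemma]\label{root}
If $f$ is pure and $n\geq D$, then $\spl{\mu,f^n\mu}{f\mu,f^{n+1}\mu}_W\leq2A$ for every marking $\mu$ and every domain $W$.
\end{lem}

\begin{proof}
For a support domain $Z$ of $f$, (M7) gives
$$\spl{\mu,f\mu}{f^n\mu,f^{n+1}\mu}_Z\geq(n-1)\epsilon-2A>2A.$$
By the Crossing Lemma we may therefore assume that $W$ is orthogonal to every support domain. Then $fW=W$, and the split in question is at most $d_W(\mu,f\mu)-d_W(\mu,f^n\mu)$. If $W$ is not an annulus, then $f$ acts trivially on $\C(W)$ and this difference is zero. If $W$ is an annulus, the difference is at most $2A$ by (M7).
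\end{proof}

Two curves with large intersection number have a large projection to some domain. We need such a domain close to one of the curves.

\begin{lem}[Nearby Domain Lemma]\label{nearby}
For each $L>0$ there is $I$ such that, whenever $i(\alpha,\beta)>I$, some domain $V$ is cut by both curves and satisfies $d_V(\alpha,\beta)\geq L$ and $i(\alpha,\partial V)\leq I$.
\end{lem}

\begin{proof}
Start with any marking whose base contains $\beta$. Let $\mu$ be its gate at $\alpha$, and let $\nu$ be the gate of $\mu$ at $\beta$. Then $d_Y(\mu,\nu)\leq2A$ unless both curves cut $Y$, in which case $d_Y(\mu,\nu)\leq d_Y(\alpha,\beta)+2A$.

If $d_Y(\mu,\nu)<L+3A$ for all $Y$, then (M2) bounds the distance from $\mu$ to $\nu$, and hence bounds $i(\alpha,\beta)$. We take $I$ above this bound. The path from (M5) then has a first vertex $\mu_t$ such that $d_V(\mu,\mu_t)\geq L+3A$ for some $V$. This gives $d_V(\mu,\nu)\geq L+2A$, so both curves cut $V$ and $d_V(\alpha,\beta)\geq L$.

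Since $d_Y(\mu,\mu_t)\leq L+4A$ for all $Y$, the pair $(\mu,\mu_t)$ lies in one of finitely many $\Mod(S)$-orbits. Each such pair has only finitely many projections exceeding $A$. Thus $i(\alpha,\partial V)$ is bounded in terms of $L$, and we take $I$ above this bound too.
\end{proof}

\subsection{The space of an overlapping family}

We now build the analogue of the tree dual to the hyperplanes of one type. It is a version of the quasi-tree of curve graphs from \cite{BBF15, BBFS19}. We include the construction because we need distances up to additive error.

Fix an overlapping family $\Y$. For a vertex $x\in\C(V)$ with $V\in\Y$, put $\pi'_V(x)=\{x\}$, and put $\pi'_W(x)=\pi'_W(V)$ for $W\neq V$. Define $d'_W$ from $\pi'_W$ as before. Theorem \ref{strong} implies that for every such vertex $x$ and all $V\neq W$ in $\Y$,
\begin{equation}\label{sp}
d'_W(x,V)>\theta\quad\Longrightarrow\quad\pi'_V(x)=\pi'_V(W).
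\end{equation}

Let $A'=\theta+4A$. We define $X(\Y)$ to be the set of pairs $p=(\mu,x)$, where $\mu$ is a marking and $x$ is a vertex as above, such that $\diam(\pi_W(\mu)\cup\pi'_W(x))\leq A'$ for all $W\in\Y$. For points of $X(\Y)$ we compute $d_W$ from the markings and $d'_W$ from the vertices. The two differ by at most $2A'$.

\begin{lem}\label{pairs}
Every vertex $x$, and every marking $\mu$, belongs to a pair in $X(\Y)$.
\end{lem}

\begin{proof}
For a vertex this follows from (M1). For a marking $\mu$ it is enough to find $V\in\Y$ with $d_W(\mu,\partial V)\leq4A$ for all $W\neq V$ in $\Y$, since we can then take $x\in\pi_V(\mu)$. Pick $V_0\in\Y$, and let $N$ be the finite set of $W\neq V_0$ in $\Y$ with $d_W(\mu,\partial V_0)>3A$. If $N$ is empty, take $V=V_0$.

Otherwise, for distinct $W,V\in N$ write $W\prec V$ if $d_V(\mu,\partial W)\leq A$. By (M3), any two elements are comparable. If $W\prec V$, then $d_V(\partial V_0,\partial W)>2A$, so $d_W(\partial V_0,\partial V)\leq A$ and $d_W(\mu,\partial V)>2A$. In particular $V\not\prec W$. If $U\prec W\prec V$, then $d_W(\partial U,\partial V)>A$, so $d_V(\mu,\partial U)\leq2A$ and $V\not\prec U$. Thus $\prec$ is a total order. Let $V$ be its first element.

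The required bound holds for $W\in N$ by definition, and for $W=V_0$ by (M3). If it failed for another $W$, we would have $d_V(\mu,\partial W)\leq A$, hence $d_W(\partial V_0,\partial V)\leq A$, and hence $W\in N$.
\end{proof}

Put $K=2\theta+4A'+6A$ and $\sigma_W(p,q)=\max\{d'_W(p,q)-K,\,0\}$. Only finitely many of these are nonzero for given $p,q$, by (M2).

\begin{prop}\label{space}
There is $\delta=\delta(S)\geq1$ such that $X(\Y)$ has a metric, invariant under the stabilizer of $\Y$, with the following properties.
\begin{enumerate}
\item $|p-q|$ is within $\delta$ of $\sum_{W\in\Y}\sigma_W(p,q)$.
\item $X(\Y)$ is $\delta$-hyperbolic.
\item If $0\leq t\leq|p-q|$, there is $z$ with $|p-z|\leq t+\delta$ and $|z-q|\leq|p-q|-t+\delta$.
\item If $\spl{a,b}{c,d}>\delta$, then $\spl{a,b}{c,d}_W>4A$ for some $W\in\Y$.
\end{enumerate}
\end{prop}

\begin{proof}
In this proof $O(1)$ denotes a quantity bounded in terms of $S$. Call $W$ \emph{relevant} for $p,q$ if $\sigma_W(p,q)>0$. Let $W\neq V$ be relevant. One of $d'_W(p,V)$ and $d'_W(q,V)$ exceeds $\theta$. In the first case two applications of \eqref{sp} give
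$$\pi'_V(W)=\pi'_V(p),\qquad\pi'_W(V)=\pi'_W(q),$$
and we write $W<V$. In the second case we get $V<W$. If $U<W<V$, then $d'_W(U,V)>\theta$, so $\pi'_U(V)=\pi'_U(W)=\pi'_U(q)$. Thus $<$ is a total order.

Given a third point $z$, we claim that $\pi'_W(z)$ equals $\pi'_W(p)$ or $\pi'_W(q)$ for all but at most two relevant $W$. Suppose $U<W<V$ were exceptions. If $d'_W(z,p)>\theta$, then \eqref{sp} gives $\pi'_U(z)=\pi'_U(q)$. If $d'_W(z,q)>\theta$, it gives $\pi'_V(z)=\pi'_V(p)$. One of these must happen, which proves the claim.

Now fix four points. By the claim, there are at most $24$ \emph{exceptional} domains outside of which the following holds: either $\sigma_W$ vanishes on all pairs of the points, or $\pi'_W$ takes exactly two values on them. In the second case $\sigma_W$ is a positive constant on pairs with different values and zero on the rest. For an exceptional domain we use $\sigma_W=d_W+O(1)$. It follows that $\sum_W\sigma_W$ satisfies the triangle inequality up to $O(1)$. Adding a constant to it on pairs of distinct points gives a metric satisfying (1).

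By the Crossing Lemma, the splits of the four points that exceed $4A$ in members of $\Y$ all correspond to the same pairing. Call this the first pairing, choosing arbitrarily if there are no such splits. Let $s_1^W,s_2^W,s_3^W$ be the sums of $\sigma_W$ over the three pairings. For a non-exceptional $W$ these are equal, unless $\pi'_W$ divides the points two against two. In that case the split in $W$ exceeds $K-\theta-4A'>4A$, so $0=s_1^W<s_2^W=s_3^W$. For an exceptional $W$, hyperbolicity of $d_W$ gives $s_2^W=s_3^W+O(1)$ and $s_1^W\leq s_2^W+O(1)$. Moreover $s_1^W=s_2^W+O(1)$ unless the split in $W$ exceeds $4A$. Summing over $W$ proves (2) and (4).

For (3), let $W_1<\dots<W_r$ be the relevant domains for $p,q$. If there are none, take $z=p$. Otherwise take a vertex on a geodesic in $\C(W_i)$ from $\pi'_{W_i}(p)$ to $\pi'_{W_i}(q)$, and complete it to a point $z$. For every $V\neq W_i$, \eqref{sp} shows that $\pi'_V(z)=\pi'_V(W_i)$ equals $\pi'_V(p)$ or $\pi'_V(q)$. For $V=W_j$ it is the former if $j>i$ and the latter if $j<i$. Therefore $|p-z|+|z-q|=|p-q|+O(1)$ and
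$$|p-z|=\sum_{j<i}\sigma_{W_j}(p,q)+\sigma_{W_i}(p,z)+O(1).$$
As $i$ and the vertex vary, this comes within $O(1)$ of every $t\in[0,|p-q|]$.
\end{proof}

\begin{corollary}\label{powers}
If $f$ is pure and preserves $\Y$, then $|p-fp|\leq2D\,|p-f^np|+\delta$ for all $p\in X(\Y)$ and $n\neq0$.
\end{corollary}

\begin{proof}
Let $N=D|n|$, so that $|p-f^Np|\leq D|p-f^np|$. The triangle inequality gives
$$\spl{p,f^Np}{fp,f^{N+1}p}\geq|p-fp|-2D\,|p-f^np|.$$
The left side is at most $\delta$, by the Root Lemma and Proposition \ref{space}(4).
\end{proof}

\section{Two-generator subgroups}

\subsection{Essential edges}

A basis $u,v$ of $F$ determines two trees on which $F$ acts, each with edge set $F$.
\begin{enumerate}
\item[(I)] The vertices are the cosets of $\langle u\rangle$ and of $\langle v\rangle$. The edge $h$ joins $h\langle u\rangle$ to $h\langle v\rangle$.
\item[(II)] The vertices are the cosets of $\langle u\rangle$. The edge $h$ joins $h\langle u\rangle$ to $hv\langle u\rangle$.
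\end{enumerate}
For either tree $T$, let $d_T$ be the distance between midpoints of edges. The reduced word for $w$ in $u,v$ has at most $2d_T(1,w)+3$ syllables.

\begin{defn}
Let $F$ act on $X(\Y)$ and fix $m\in X(\Y)$. An edge $e$ of $T$ is \emph{essential} if $\spl{am,bm}{cm,dm}>\delta$ whenever the edges $a,b$ lie on one side of $e$ and the edges $c,d$ lie on the other.
\end{defn}

We will find $m$ by minimizing displacement. For an isometry $f$ of $X(\Y)$, write $\Delta_f(x)=|x-fx|$ and $a_f(x)=(f^{-1}x\cdot fx)_x$. Applying Lemma \ref{chain}(2) to the orbit of $x$ gives
\begin{equation}\label{fold}
\Delta_f(x)\leq\ell(f)+2a_f(x)+2\delta.
\end{equation}

\begin{lem}\label{descent}
Suppose $0\leq t\leq a_f(x)$ and $2t\leq\Delta_f(x)$. If $|z-x|\leq t+\delta$ and $(z\cdot fx)_x\geq t-2\delta$, then $\Delta_f(z)\leq\Delta_f(x)-2t+14\delta$.
\end{lem}

\begin{proof}
Write $\Delta=\Delta_f(x)$. Hyperbolicity gives $(z\cdot f^{-1}x)_x\geq t-3\delta$. Hence $|z-fx|\leq\Delta-t+5\delta$ and $|fz-x|\leq\Delta-t+7\delta$. The four point condition for $z,fz,x,fx$ now gives
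$$\Delta_f(z)+\Delta\leq\max\{2t+2\delta,\ 2\Delta-2t+12\delta\}+2\delta,$$
and the second term in the maximum is the larger.
\end{proof}

The point $z$ that Proposition \ref{space}(3) provides for $x$, $fx$ and $t$ satisfies $(z\cdot fx)_x\geq t-\delta$, so the lemma applies to it.

\begin{lem}[Balancing Lemma]\label{balance}
Let $f,g$ be isometries of $X(\Y)$ and let $E=\inf_x\max\{\Delta_f(x),\Delta_g(x)\}$. Suppose that $E\geq\max\{\ell(f),\ell(g)\}+60\delta$, and choose $m$ with $\Delta_f(m),\Delta_g(m)\leq E+\delta$.
\begin{enumerate}
\item $\Delta_f(m)$ and $\Delta_g(m)$ are at least $E-22\delta$.
\item $(fm\cdot gm)_m\leq10\delta$.
\item If $|x-m|\geq50\delta$ and $\Delta_f(x)\leq E+\delta$, then $(x\cdot fm)_m\geq15\delta$. The same holds for $g$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $z$ be given by Proposition \ref{space}(3) for $m$, $fm$ and $t=10\delta$. Suppose $\Delta_g(m)<E-22\delta$. Then $\Delta_g(z)<E$. Also $\Delta_f(m)\geq E$, so \eqref{fold} and Lemma \ref{descent} give $\Delta_f(z)<E$. This contradicts the definition of $E$, and (1) follows by symmetry.

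By (1) and \eqref{fold}, both $a_f(m)$ and $a_g(m)$ are at least $18\delta$. If (2) failed, we would have $(z\cdot gm)_m\geq t-2\delta$. Lemma \ref{descent} would then bring both displacements at $z$ below $E$.

For (3), suppose $(x\cdot fm)_m<15\delta$. Since $a_f(m)\geq18\delta$, we get $(x\cdot f^{-1}m)_m<16\delta$. As $\Delta_f(m)\geq38\delta$, Lemma \ref{chain}(1) applies to $x,m,fm,fx$ and gives
$$E+\delta\geq\Delta_f(x)\geq2|x-m|+(E-22\delta)-64\delta.$$
Thus $|x-m|<50\delta$.
\end{proof}

\subsection{The existence of essential edges}

Put $R=1000D\delta$. Recall that the commutators of any two bases of $F$ are conjugate up to inversion, so they have the same value of $\ell$ in any action.

\begin{prop}\label{existence}
Let $F$ act on $X(\Y)$ through pure mapping classes that preserve $\Y$, and suppose that the commutator of a basis has $\ell\geq R$. Then there are a basis $u,v$, a tree $T$ of type (I) or (II), and a point $m$ such that every edge of $T$ is essential and $|m-wm|\geq d_T(1,w)$ for all $w\in F$.
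\end{prop}

\begin{proof}
We first choose the basis, the tree, and a pair $f,g$ to which the Balancing Lemma applies.

{\bf Case 1:} Some basis has $\ell(u),\ell(v)\leq51\delta$. Take $T$ of type (I), with $f=u$ and $g=v$. The commutator is a word of length four in $f,g$, so $E\geq R/4$. The Balancing Lemma therefore applies.

{\bf Case 2:} There is no such basis. Choose a basis $u,v$ with $\ell(u)$ within $\delta$ of the infimum of $\ell$ over all primitive elements. Any $w$ that forms a basis with $u$ has $\ell(w)\geq50\delta$. This follows from the case assumption if $\ell(u)\leq51\delta$, and from the choice of $u$ otherwise. Take $T$ of type (II), with $f=u$ and $g=vuv^{-1}$. The commutator is $fg^{-1}$, so $E\geq R/2$.

We claim that $E\geq\ell(u)+60\delta$. If not, then $\ell(u)>440\delta$, and there is $x$ such that $\Delta_u$ is less than $\ell(u)+60\delta$ at both $x$ and $y=v^{-1}x$. Write $\Delta=\Delta_u(x)$. Lemma \ref{descent} with $t=\min\{a_u(x),\Delta/2\}$ gives $2t\leq74\delta$, so $a_u(x)\leq37\delta$.

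Choose $x'=u^kx$ whose distance from $y$ is within $\delta$ of the infimum over $k$. Both products $(y\cdot u^{\pm1}x')_{x'}$ are at most $(\Delta+\delta)/2$, and the smaller is at most $a_u(x)+\delta\leq38\delta$. Applying Lemma \ref{chain}(1) to $y,x',ux',uy$ gives $\Delta_u(y)\geq2|y-x'|-79\delta$. Hence
$$\ell(vu^k)\leq|y-x'|\leq\ell(u)/2+70\delta<\ell(u)-\delta.$$
This contradicts the choice of $u$ and proves the claim.

In both cases let $m$ be given by the Balancing Lemma. The other edges at the first endpoint of the edge $1$ are the $f^n$ with $n\neq0$ and, in Case 2, all the $u^nv^{-1}$. At the second endpoint they are the $g^n$ with $n\neq0$ and, in Case 2, all the $vu^n$.

Each such edge $h$ has $|hm-m|\geq50\delta$. For powers of $f$ and $g$ this follows from Corollary \ref{powers}, because $E-22\delta>100D\delta+\delta$. The remaining edges form bases with $u$, so they have $\ell(h)\geq50\delta$.

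If $h$ is at the first endpoint, then $\Delta_f(hm)$ equals $\Delta_f(m)$ or $\Delta_g(m)$. The Balancing Lemma then gives $(hm\cdot fm)_m\geq15\delta$. Likewise $(h'm\cdot gm)_m\geq15\delta$ for $h'$ at the second endpoint. Since $(fm\cdot gm)_m\leq10\delta$, we obtain $(hm\cdot h'm)_m\leq12\delta$.

By equivariance, if $h_0,\dots,h_r$ are the edges of a geodesic in $T$, then the points $h_im$ satisfy Lemma \ref{chain}(2) with $a=12\delta$. This gives $|m-wm|\geq d_T(1,w)$.

Finally, let $b$ be any edge on the first side of the edge $1$, and let $h$ follow $1$ on the geodesic to $b$. Lemma \ref{chain}(2) gives $(bm\cdot hm)_m\geq37\delta$, so $(bm\cdot fm)_m\geq14\delta$. The same holds on the second side with $g$ in place of $f$. Thus Gromov products at $m$ are at least $13\delta$ for edges on the same side and at most $12\delta$ for edges on opposite sides. By \eqref{gromov} the edge $1$ is essential, and so are its translates.
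\end{proof}

\subsection{The subgroup $\Gamma$}

The following use of residual finiteness is a variant of the separability argument in \cite[Lemma 2.1]{BBF21}, credited there to Leininger and McReynolds. Part (2) is our analogue of the absence of inter-osculation.

\begin{lem}\label{deep}
For each $I\geq0$ there is a finite index normal subgroup of pure mapping classes whose elements $\gamma$ satisfy the following, for all curves $\alpha,\beta$.
\begin{enumerate}
\item Either $\gamma\alpha=\alpha$ or $i(\alpha,\gamma\alpha)>I$.
\item If $0<i(\alpha,\beta)\leq I$, then $i(\alpha,\gamma\beta)>0$.
\end{enumerate}
\end{lem}

\begin{proof}
There are finitely many orbits of pairs $\alpha\neq\beta$ with $i(\alpha,\beta)\leq I$. Write $T_\alpha$ for the Dehn twist. For such pairs the elements $T_\alpha T_\beta^{-1}$ are nontrivial, and so are the commutators $[T_\alpha,T_\beta]$ when $i(\alpha,\beta)>0$. Choose a finite index normal subgroup of pure classes that misses these finitely many conjugacy classes. Modulo this subgroup, $T_{\gamma\alpha}$ equals $T_\alpha$, which gives (1). If $i(\alpha,\gamma\beta)=0$, then $T_\alpha$ commutes with $T_\beta$ modulo the subgroup, which gives (2).
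\end{proof}

Let $\Gamma_0$ be such a subgroup for $I=0$. Every $\Gamma_0$-orbit of domains is an overlapping family. Indeed, $Y$ and $\gamma Y$ cannot be properly nested. If they were orthogonal, then $\gamma$ would send a non-peripheral curve of $Y$, or its core, to a distinct disjoint curve.

\begin{lem}\label{depth}
There is $I_1$ with the following property. Let $c\in\Gamma_0$ satisfy Lemma \ref{deep}(1) with $I=I_1$. Suppose $c$ preserves a non-annular domain $Z$ and restricts nontrivially to it. Then there is a $\Gamma_0$-orbit whose members contained in $Z$ form a family $\Y$ with $\ell(c)\geq R$ on $X(\Y)$.
\end{lem}

\begin{proof}
Some support domain $Y$ of $c$ is not orthogonal to $Z$. The curves of $\partial Z$ are fixed by $c$, so they do not cut $Y$. Hence $Y\subseteq Z$.

Suppose $Y$ is an annulus, about which $c$ twists $k\neq0$ times. There is a curve $\beta$ that meets its core once or twice and misses the other support domains. Then $0<i(\beta,c\beta)\leq4|k|$. If $I_1\geq4R$, then $|k|>R$, and the orbit of $Y$ works by Proposition \ref{space}(1).

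Suppose $c$ is pseudo-Anosov on $Y$, and that $\tau(c)<R$ for each of the families in question. The number of these families is at most the number of $\Gamma_0$-orbits of domains. If $d_W(p,q)\geq2K+4A'$, then $d_W(p,q)\leq2\sigma_W(p,q)$. So (M2) and Proposition \ref{space}(1) bound the stable word length of $c|_Y$ in $\Mod(Y)$ in terms of $S$ and $\Gamma_0$. Orbit maps to Teichm\"uller space are Lipschitz, so the dilatation of $c|_Y$ is bounded as well. There are only finitely many conjugacy classes with bounded dilatation on each topological type of domain \cite[Chapter 14]{FM12}. Thus some curve $\alpha$ in $Y$ has $c\alpha\neq\alpha$ and $i(\alpha,c\alpha)$ bounded. Taking $I_1$ above this bound gives a contradiction.
\end{proof}

Put $L=R+2A+2A'+K+(2D+8)\delta$. Let $I$ be at least $I_1$ and at least the constant that the Nearby Domain Lemma provides for $L$. We define $\Gamma$ to be the intersection of $\Gamma_0$ with a subgroup given by Lemma \ref{deep} for this $I$.

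\begin{prop}\label{family}
Suppose $u,v\in\Gamma$ do not commute. Then there are a support domain $Z$ of $u$ and a $\langle u,v\rangle$-invariant overlapping family $\Y$ such that no member of $\Y$ is orthogonal to $Z$ and $\ell([u,v])\geq R$ on $X(\Y)$.
\end{prop}

\begin{proof}
Write $u'=vuv^{-1}$ and $c=[u,v]=uu'^{-1}$.

{\bf Case 1:} $v$ preserves every support domain of $u$. Then $v$ permutes the reducing curves of $u$, and so fixes each of them by Lemma \ref{deep}(1). Suppose that $c$ restricts trivially to every pseudo-Anosov component of $u$. Then $c$ is a product of twists about the reducing curves, so it is central in $\langle u,v\rangle$. Solvable subgroups of $\Mod(S)$ are virtually abelian \cite{BLM83}, so $c^{n^2}=[u^n,v^n]=1$ for some $n>0$. This is impossible, because $\Gamma$ is torsion-free.

Hence $c$ restricts nontrivially to some pseudo-Anosov component $Z$ of $u$. The family provided by Lemma \ref{depth} is invariant under $u$ and $v$, and its members lie in $Z$.

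{\bf Case 2:} $vZ\neq Z$ for some support domain $Z$ of $u$. Then $Z$ and $vZ$ overlap, so some curve $\alpha$ of $\partial Z$ has $v\alpha\neq\alpha$. Thus $i(\alpha,v\alpha)>I$. The Nearby Domain Lemma gives $V$ with $d_V(\alpha,v\alpha)\geq L$ and $i(\alpha,\partial V)\leq I$. Let $\Y=\Gamma V$.

We claim that $\alpha$ cuts every $\gamma V\in\Y$. If $\alpha$ meets $\partial V$, then it meets $\gamma\,\partial V$ by Lemma \ref{deep}(2). Otherwise $\alpha$ is a non-peripheral curve in $V$. In that case $\gamma\alpha$ is a non-peripheral curve in $\gamma V$, and it equals or meets $\alpha$. This proves the claim. In particular, no member of $\Y$ is orthogonal to $Z$.

By Lemma \ref{pairs} there is $p=(\mu,x)\in X(\Y)$ with $\alpha$ in the base of $\mu$. Since $u$ fixes $\alpha$, we have $d_W(\mu,u^k\mu)\leq A$ for all $W\in\Y$. Hence $|p-u^kp|\leq\delta$ for all $k$. We next show that
\begin{equation}\label{rotate}
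(q\cdot uq)_p\leq(D+1)\delta\qquad\text{for all }q\in X(\Y).
\end{equation}
Let $\nu$ be the marking of $q$, and let $\nu'$ be its gate at $\alpha$. Since $\alpha$ does not cut $Z$,
$$\spl{\nu,\nu'}{u^D\nu,u^D\nu'}_Z\geq D\epsilon-2A>2A.$$
The Crossing Lemma gives $\spl{\nu,u^D\nu}{\nu',u^D\nu'}_W\leq2A$ for all $W\in\Y$. The markings $\nu'$, $u^D\nu'$ and $\mu$ all contain $\alpha$, so $\spl{\nu,u^D\nu}{\mu,\mu}_W\leq4A$. By Proposition \ref{space}(4),
$$(q\cdot u^Dq)_p=\spl{q,u^Dq}{p,p}\leq\delta.$$
On the other hand, $(u^iq\cdot u^{i+1}q)_p\geq(q\cdot uq)_p-\delta$ for each $i$. Hyperbolicity then gives $(q\cdot u^Dq)_p\geq(q\cdot uq)_p-D\delta$, and \eqref{rotate} follows.

Translating by $v$, we see that $u'$ moves $vp$ by at most $\delta$ and satisfies \eqref{rotate} at $vp$. Consider the sequence $z_{2j}=c^jp$, $z_{2j+1}=c^juvp$. Its Gromov products at $z_0$ and $z_1$ are
$$(u'vp\cdot uvp)_p\qquad\text{and}\qquad(u^{-1}p\cdot u'^{-1}p)_{vp}.$$
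Both are at most $a=(D+2)\delta$. Consecutive terms of the sequence are at distance at least $|p-vp|-\delta$. Using the term $\sigma_V$ in Proposition \ref{space}(1), this is at least
$$L-2A-2A'-K-2\delta=R+2a+2\delta.$$
Lemma \ref{chain}(2) now gives $\ell(c)\geq\tau(c)\geq2R$.
\end{proof}

\subsection{The main theorem}

Fix $\phi:F\to\Gamma$ with non-abelian image, and let $F$ act through $\phi$. No basis of $F$ has commuting images, so Proposition \ref{family} applies to every basis. The next lemma says that the powers of a generator cannot be undone by the rest of a word.

\begin{lem}[Blocking Lemma]\label{block}
Let $u,v$ be a basis of $F$. There are a support domain $Z$ of $\phi(u)$, a marking $\mu$ and a constant $C$ with the following property. If the reduced word for $g\in F$ does not begin with $u^{\pm1}$, then $(g\mu\cdot u^n\mu)_\mu\leq C$ in $\C(Z)$ for all $n$.
\end{lem}

\begin{proof}
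Take $Z$ and $\Y$ from Proposition \ref{family}. Proposition \ref{existence} gives a possibly different basis $u_1,v_1$, a tree $T$ and a point $m$. Let $\mu$ be the marking of $m$.

Suppose the Gromov products tend to infinity along a sequence $g_j,n_j$. Then $|g_j|$ and $|n_j|$ tend to infinity. After passing to a subsequence, $g_j\to\xi$ and $u^{n_j}\to\eta$ in $\partial F$. Here $\eta$ is fixed by $u$, while $\xi$ is not, since it begins with $v^{\pm1}$.

Consider the line from $\xi$ to $\eta$ in the Cayley tree of $u_1,v_1$. Both letters occur on it. Otherwise a nontrivial element would fix both $\xi$ and $\eta$, and it would share exactly one fixed point with $u$, which cannot happen in a free group. So the line contains an edge labeled $v_1$, and also a vertex at which the letter changes. The former determines an edge of the tree of type (II), and the latter an edge of the tree of type (I). In either case we obtain an edge $e$ of $T$ that has $g_j$ on one side and $u^{n_j}$ on the other for all large $j$.

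Fix $h$ on the first side and $h'$ on the second. Since $e$ is essential, Proposition \ref{space}(4) gives $W_j\in\Y$ with
$$\spl{g_j\mu,h\mu}{u^{n_j}\mu,h'\mu}_{W_j}>4A.$$
By \eqref{gromov}, the split $\spl{g_j\mu,u^{n_j}\mu}{h\mu,h'\mu}_Z$ tends to infinity. For large $j$ the Crossing Lemma then makes $W_j$ orthogonal to $Z$, contrary to the choice of $\Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $\|w\|$ for the word length of $\phi(w)$ in $\Mod(S)$. We must bound the length of $w$ in some basis of $F$ by a linear function of $\|w\|$.

Apply Proposition \ref{family} to any basis, and then apply Proposition \ref{existence}. We obtain a basis $u,v$ in which the number of syllables of $w$ is at most $2|m-wm|+3$. By Proposition \ref{space}(1) and (M2), this is bounded by a linear function of $\|w\|$. It remains to bound the sum of the large exponents. We do this for the powers of $u$, and the same argument applies to $v$.

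Take $Z,\mu,C$ from the Blocking Lemma for this basis, and choose $n_0$ with $\epsilon n_0\geq8C+4A$. Let $u^{n_1},\dots,u^{n_k}$ be, in order, the $u$-syllables of $w$ with $|n_i|\geq n_0$. Let $w_i$ be the prefix of $w$ before $u^{n_i}$, and put $p_i=w_i\mu$ and $q_i=w_iu^{n_i}\mu$.

Fix a domain $Y$ and an index $i$ with $w_iZ=Y$. Let $y$ be either $w\mu$ or some $p_j$ with $j>i$. Measuring in $\C(Y)$, the Blocking Lemma gives
$$(\mu\cdot q_i)_{p_i}\leq C,\qquad(p_i\cdot y)_{q_i}\leq C.$$
Also $d_Y(p_i,q_i)\geq\epsilon|n_i|$. Lemma \ref{chain}(1), with constant $A$, gives
$$d_Y(\mu,y)\geq d_Y(\mu,p_i)+\epsilon|n_i|-4C-2A\geq d_Y(\mu,p_i)+\epsilon|n_i|/2.$$
Applying this in turn to each index with $w_iZ=Y$, we find that
$$d_Y(\mu,w\mu)\geq\frac{\epsilon}{2}\sum_{i\,:\,w_iZ=Y}|n_i|.$$
When the sum is nonempty, the right side exceeds $A$. Summing over $Y$ and using (M2), we bound $\sum_i|n_i|$ by a linear function of $\|w\|$. All the constants are independent of $w$, so this completes the proof.
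\end{proof}

\begin{proof}[Proof of Corollary \ref{undistorted}]
Abelian subgroups of $\Mod(S)$ are undistorted \cite{FLM01}. In the non-abelian case, the kernel of $\phi$ is bounded by Theorem \ref{main}. It is therefore trivial, and the image of $\phi$ is undistorted.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cc}]
A finitely generated subgroup is convex cocompact if and only if it is undistorted and purely pseudo-Anosov \cite{BBKL20}. This gives the first statement.

For the second, a nontrivial element of $H$ that is not pseudo-Anosov fixes a curve, and so gives a $\mathbb{Z}^2$ in the extension. If there is no such element, then $H$ is convex cocompact. It is also free, by Theorem \ref{main} or because a torsion-free abelian purely pseudo-Anosov group is cyclic. The extension of a free convex cocompact group is hyperbolic \cite{FM02}.
\end{proof}

\section{Counterexamples in other settings}\label{counter}

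\subsection{The full mapping class group}

Let $S$ be the twice-punctured torus. Pushing one puncture gives a free subgroup $F_2<\Mod(S)$ of rank two. It is normalized by a mapping class $t$ that acts on its abelianization by a hyperbolic matrix. For a basis element $a$, the element $t^nat^{-n}$ has length at most linear in $n$ in $\Mod(S)$, and exponential in $n$ in $F_2$. This is the figure-eight knot example used in \cite{Car14}. So a free two-generator subgroup can be distorted, and the passage to finite index is necessary.

\subsection{Three generators}

Suppose $S$ contains two disjoint non-annular domains. Then every finite index subgroup of $\Mod(S)$ contains a copy of $F(a,b)\times F(a,b)$, generated by powers of Dehn twists. Consider the familiar fiber product
$$H=\langle(a,a),\ (b,b),\ (1,[a,b])\rangle.$$
It contains $(1,[a^n,b^n])$, whose length in $\Mod(S)$ is at most linear in $n$. A word for this element that uses the third generator $j$ times expresses $[a^n,b^n]$ as a product of $j$ conjugates of $[a,b]^{\pm1}$. Comparing areas in $\mathbb{Z}^2$ gives $j\geq n^2$. Thus Corollary \ref{undistorted} fails for three generators, whichever finite index subgroup we choose.

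This $H$ contains reducible elements, so it leaves open the analogue of Corollary \ref{cc}.

\begin{ques}
For each $k$, is there a finite index subgroup of $\Mod(S)$ in which every $k$-generator purely pseudo-Anosov subgroup is convex cocompact?
\end{ques}

\begin{ques}
Is every two-generator subgroup of the Torelli group of a closed surface undistorted in the mapping class group?
\end{ques}

\begin{thebibliography}{BKMM12}

\bibitem[Bau81]{Bau81} A. Baudisch, \emph{Subgroups of semifree groups}, Acta Math. Acad. Sci. Hungar. 38 (1981).

\bibitem[BBF15]{BBF15} M. Bestvina, K. Bromberg and K. Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES 122 (2015).

\bibitem[BBF21]{BBF21} M. Bestvina, K. Bromberg and K. Fujiwara, \emph{Proper actions on finite products of quasi-trees}, Ann. H. Lebesgue 4 (2021).

\bibitem[BBFS19]{BBFS19} M. Bestvina, K. Bromberg, K. Fujiwara and A. Sisto, \emph{Acylindrical actions on projection complexes}, Enseign. Math. 65 (2019).

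\bibitem[BBKL20]{BBKL20} M. Bestvina, K. Bromberg, A. Kent and C. Leininger, \emph{Undistorted purely pseudo-Anosov groups}, J. Reine Angew. Math. 760 (2020).

\bibitem[Beh06]{Beh06} J. Behrstock, \emph{Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. 10 (2006).

\bibitem[BHS19]{BHS19} J. Behrstock, M. Hagen and A. Sisto, \emph{Hierarchically hyperbolic spaces II}, Pacific J. Math. 299 (2019).

\bibitem[BKMM12]{BKMM12} J. Behrstock, B. Kleiner, Y. Minsky and L. Mosher, \emph{Geometry and rigidity of mapping class groups}, Geom. Topol. 16 (2012).

\bibitem[BLM83]{BLM83} J. Birman, A. Lubotzky and J. McCarthy, \emph{Abelian and solvable subgroups of the mapping class group}, Duke Math. J. 50 (1983).

\bibitem[Car14]{Car14} M. Carr, \emph{Two-generator subgroups of right-angled Artin groups are quasi-isometrically embedded}, arXiv:1412.0642.

\bibitem[CLM12]{CLM12} M. Clay, C. Leininger and J. Mangahas, \emph{The geometry of right-angled Artin subgroups of mapping class groups}, Groups Geom. Dyn. 6 (2012).

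\bibitem[Del91]{Del91} T. Delzant, \emph{Sous-groupes \`a deux g\'en\'erateurs des groupes hyperboliques}, in Group theory from a geometrical viewpoint, World Scientific, 1991.

\bibitem[DKL14]{DKL14} S. Dowdall, A. Kent and C. Leininger, \emph{Pseudo-Anosov subgroups of fibered 3-manifold groups}, Groups Geom. Dyn. 8 (2014).

\bibitem[FLM01]{FLM01} B. Farb, A. Lubotzky and Y. Minsky, \emph{Rank-1 phenomena for mapping class groups}, Duke Math. J. 106 (2001).

\bibitem[FM02]{FM02} B. Farb and L. Mosher, \emph{Convex cocompact subgroups of mapping class groups}, Geom. Topol. 6 (2002).

\bibitem[FM12]{FM12} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[Fuj15]{Fuj15} K. Fujiwara, \emph{Subgroups generated by two pseudo-Anosov elements in a mapping class group. II}, Trans. Amer. Math. Soc. 367 (2015).

\bibitem[Gro74]{Gro74} E. Grossman, \emph{On the residual finiteness of certain mapping class groups}, J. London Math. Soc. 9 (1974).

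\bibitem[HW08]{HW08} F. Haglund and D. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).

\bibitem[Iva92]{Iva92} N. Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Amer. Math. Soc., 1992.

\bibitem[KLS09]{KLS09} A. Kent, C. Leininger and S. Schleimer, \emph{Trees and mapping class groups}, J. Reine Angew. Math. 637 (2009).

\bibitem[KMT17]{KMT17} T. Koberda, J. Mangahas and S. Taylor, \emph{The geometry of purely loxodromic subgroups of right-angled Artin groups}, Trans. Amer. Math. Soc. 369 (2017).

\bibitem[KW03]{KW03} I. Kapovich and R. Weidmann, \emph{Nielsen methods and groups acting on hyperbolic spaces}, Geom. Dedicata 98 (2003).

\bibitem[LM10]{LM10} C. Leininger and D. Margalit, \emph{Two-generator subgroups of the pure braid group}, Geom. Dedicata 147 (2010).

\bibitem[LR23]{LR23} C. Leininger and J. Russell, \emph{Pseudo-Anosov subgroups of general fibered 3-manifold groups}, Trans. Amer. Math. Soc. Ser. B 10 (2023).

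\bibitem[MM99]{MM99} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves I}, Invent. Math. 138 (1999).

\bibitem[MM00]{MM00} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves II}, Geom. Funct. Anal. 10 (2000).

\bibitem[OP26]{OP26} S. Oh and J. Park, \emph{From algebraic orthogonality to RAAG embedding obstructions in hierarchically hyperbolic groups}, arXiv:2608.09535.

\bibitem[Run21]{Run21} I. Runnels, \emph{Effective generation of right-angled Artin groups in mapping class groups}, Geom. Dedicata 214 (2021).

\end{thebibliography}
\end{document}
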